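\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\renewcommand{\baselinestretch}{1.2}
\def\E{{\bf E}}
\def\P{{\bf P}}
\def\Z{{\bf Z}}
\def\ee{\varepsilon}
\def\supp{\mathop{\rm supp}}
\def\En{{\cal E}}

\begin{document}

\begin{center}
{\large \bf WHICH GROUPS FORCE A RANDOM WALK IN\\ RANDOM ENVIRONMENT TO BE TRANSIENT?}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\noindent{\bf SUMMARY:}\\
Consider random walks on a Cayley graph whose transition probabilities
form a stationary field, with no assumption of reversibility or mixing.
All such walks with square-integrable log-probabilities are transient if
and only if simple random walk returns at time $n$ with probability
$O(\exp(-cn^{1/3}))$. All those with integrable log-probabilities are
transient if and only if the F\o lner function grows at least
exponentially. Under the latter condition every elliptic i.i.d.\
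environment is transient, whatever its distribution. In particular,
Kalikow's transience problem has a positive answer on every group of
exponential growth.

\bigskip\bigskip

Pemantle and Peres (1996) asked which graphs keep a random walk transient
however the environment is randomized. For environments built from
i.i.d.\ resistances they reduced the question to percolation, and on a
tree their criterion is positive dimension, a strong form of exponential
growth. On a Cayley graph the criterion is now known to hold whenever
simple random walk is transient (Hutchcroft 2023; see also Diskin, Easo,
Radhakrishnan, Sudakov and Tassion 2026).

These results use both independence and reversibility. Without
independence there are recurrent stationary environments on every lattice
$\Z^d$ (Durrett 1986). Without reversibility Rayleigh's principle is lost,
and one meets the problem of Kalikow (1981): is every elliptic i.i.d.\
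environment on $\Z^d$, $d\ge3$, transient? The same can be asked of any
transient Cayley graph. Sabot (2011) answered it on all of them when the
transition probabilities have a Dirichlet law. Other known cases include
small isotropic disorder on $\Z^d$ (Bricmont and Kupiainen 1991;
Bolthausen and Zeitouni 2007) and Cayley trees (Athreya, Bandyopadhyay and
Dasgupta 2014). On nonamenable groups, transience can be drawn from the
theory of amenable equivalence relations (cf.\ Adams and Lyons 1991;
Aldous and Lyons 2007), so the difficulty lies with amenable groups.

This note determines, for each logarithmic moment condition, the groups on
which all stationary environments are transient. It then solves Kalikow's
problem on a class of groups that contains all groups of exponential
growth and, conjecturally, all groups that are not virtually nilpotent.
It does not solve the problem on $\Z^d$ itself; see Remark~3.

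Let $G$ be the Cayley graph of an infinite group $\Gamma$ with respect to
a finite symmetric generating set. Write $D$ for its degree and $o$ for
the identity. An {\em environment} assigns to each vertex $x$ a random
probability vector $p(x,\cdot)$ on the neighbors of $x$. All entries are
assumed positive (ellipticity), but no uniform lower bound is imposed. The
environment is {\em stationary} if its law is invariant under left
multiplication by $\Gamma$, and {\em i.i.d.} if in addition the vectors at
distinct vertices are independent. It is {\em reversible} if $p(x,y)$ is
proportional at each $x$ to a symmetric conductance. Write $\partial A$
for the set of edges leaving a set $A$ of vertices. Given $q>0$, put
$$\En(f)=\sum_{{\rm edges}\ xy}|f(x)-f(y)|^q .$$

\medskip
\noindent{\bf Theorem:} {\it Let $G$ be as above.
\begin{quote}
$(i)$ For each $q\in(0,\infty)$ these three statements are equivalent:
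$(a)$ every stationary environment satisfying
\begin{equation}\label{moment}
\E\Big(\log\frac1{p(o,y)}\Big)^q<\infty\qquad\mbox{for all }y\sim o
\end{equation}
is almost surely transient; $(b)$ every reversible stationary environment
satisfying~(\ref{moment}) is almost surely transient; $(c)$ there is a
$c>0$ such that all nonzero finitely supported functions $f$ satisfy
\begin{equation}\label{profile}
\En(f)\ \ge\ \frac{c}{\log^q(1+|\supp f|)}\sum_x|f(x)|^q .
\end{equation}

$(ii)$ Suppose $(c)$ holds with $q=1$, as it does when $\Gamma$ has
exponential growth. Then every i.i.d.\ environment on $G$ is almost surely
transient, with no moment assumption. So is every stationary environment
with a finite range of dependence.
\end{quote}}

For $q\le1$, condition $(c)$ amounts to the isoperimetric inequality
\begin{equation}\label{iso}
|\partial A|\ \ge\ \frac{c\,|A|}{\log^q(1+|A|)}
\qquad\mbox{for all finite nonempty }A .
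\end{equation}
Indeed (\ref{iso}) is (\ref{profile}) for indicators, and integrating
(\ref{iso}) over the level sets of $|f|^q$ gives back (\ref{profile}).
When $q=1$ it says that the F\o lner function grows at least
exponentially. Coulhon and Saloff-Coste (1993) proved this for all groups
of exponential growth. These include all solvable groups and all linear
groups that are not virtually nilpotent. For $q=2$, condition $(c)$ is a
Faber--Krahn inequality. It is equivalent to the bound $C\exp(-c'n^{1/3})$
on the $n$-step return probability of simple random walk (Coulhon 1996).

\medskip
{\sc Proof:} Three known facts will be used. The first is the mass
transport principle (Benjamini, Lyons, Peres and Schramm 1999): if the law
of a random array $T(x,y)\ge0$ is invariant under the diagonal action of
$\Gamma$, then
$$\E\sum_yT(o,y)=\E\sum_xT(x,o).$$
The second is that an irreducible recurrent Markov chain has a positive
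invariant measure $\pi$, unique up to a constant factor, and that
$\pi(x)/\pi(z)$ is the expected number of visits to $x$ during an
excursion from $z$. The third, needed only for~$(ii)$, is due to Easo,
Severo and Tassion (2025): on a transient Cayley graph there is a
$\Lambda<\infty$ such that, for every $m$, at most $\Lambda^m$ minimal
edge cutsets of size $m$ separate $o$ from infinity. The letter $C$
denotes constants depending only on $G$ and $q$.

\medskip
$(i)$ Plainly $(a)$ implies $(b)$. For $(b)\Rightarrow(c)$, suppose that
(\ref{profile}) fails for every $c>0$. We claim that for each $\eta>0$
there is an $f:\Gamma\to[0,1]$, with support of finite size $n\ge1$, such
that
\begin{equation}\label{flat}
|\{f=1\}|\ge2^{-q-1}n,\qquad \En(f)\le\frac{\eta\,n}{\log^q(1+n)} .
\end{equation}
This follows by dyadic truncation. Take $h\ge0$ violating (\ref{profile})
with a small constant. For $i\in\Z$ let $h_i=\min\{1,(2^{-i}h-1)_+\}$ and
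$v_i=|\{h>2^i\}|$. Then $\sum_i2^{iq}\En(h_i)\le C\En(h)$, and
$S=\sum_i2^{iq}v_i$ is comparable to $\sum_xh(x)^q$. Call $i$ regular if
$v_{i+1}\ge2^{-q-1}v_i$. The irregular indices contribute at most $S/2$ to
the sum $\sum_i2^{(i+1)q}v_{i+1}=S$, so the regular ones contribute at
least $2^{-q-1}S$ to $\sum_i2^{iq}v_i$. Some regular $i$ with $v_i>0$
therefore has $\En(h_i)/v_i\le C\En(h)/\sum_x h(x)^q$, and $f=h_i$ proves
the claim. Since $f$ falls from $1$ to $0$ along a path of at most $n$
edges, $\En(f)\ge n^{-q}$. Thus $n\to\infty$ as $\eta\to0$.

Mark each $\gamma\in\Gamma$ independently with probability $1/n$. For
marked $\gamma$ put
$$f_\gamma(x)=f(\gamma^{-1}x),\qquad
b_\gamma(x)=\Big(f_\gamma(x)-\max_{\gamma'\ne\gamma}f_{\gamma'}(x)\Big)_+ ,$$
the maximum being over marked elements. The functions $b_\gamma$ have
disjoint supports. With $t=2\log(1+n)$, define a stationary field on
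vertices and edges, with values in $[0,t]$, by
$$W(x)=t\sum_\gamma b_\gamma(x),\qquad
W(xy)=t\sum_\gamma\min\{b_\gamma(x),b_\gamma(y)\} .$$
It vanishes on every edge leaving the support of some $b_\gamma$. Moreover
$0\le W(x)-W(xy)\le2t\max_\gamma|f_\gamma(x)-f_\gamma(y)|$. Hence
(\ref{flat}) gives
$$\E\big(W(x)-W(xy)\big)^q\le C\eta,\qquad
\P(W(o)=t)\ge2^{-q-1}(1-1/n)^{n-1}\ge2^{-q-1}e^{-1}.$$

Take independent fields $W_1,W_2,\ldots$ of this kind, with parameters
$\eta_j,f_j,n_j,t_j$. Let $\eta_j$ decrease so fast that three conditions
hold. First, $\sum_j(W_j(x)-W_j(xy))$ has a finite $q$th moment. Second,
$t_j\ge4(t_1+\cdots+t_{j-1})$. Third, with probability at least
$1-2^{-j}$, we have $|W_j(xy)-W_j(o)|\le2^{-j}$ on all the finitely many
edges that touch a translate of some $\supp f_i$, $i<j$, containing $o$.
Give the edge $xy$ the conductance
$$\exp\sum_j\big(W_j(xy)-W_j(o)\big).$$
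The series converges by the first condition. The resulting $p(x,y)$ is
proportional to $\exp(-\sum_j(W_j(x)-W_j(xy)))$, so the environment is
stationary and satisfies (\ref{moment}).

Almost surely $W_j(o)=t_j$ for infinitely many $j$. For such $j$ the
vertex $o$ lies in a set of at most $n_j$ vertices on whose boundary $W_j$
vanishes. When $j$ is large, the second and third conditions bound the
total conductance of this boundary by $Dn_j\exp(1-3t_j/4)$, which tends to
zero. The walk is recurrent and $(b)$ fails.

\medskip
We turn to the main implication, $(c)\Rightarrow(a)$. The idea is that a
recurrent walk must enclose each vertex, at infinitely many scales, in a
well whose depth is comparable to the logarithm of its volume. By
(\ref{profile}) the walls of such wells cost a fixed amount per enclosed
vertex, and (\ref{moment}) cannot pay this infinitely often.

Suppose a stationary environment is recurrent with positive probability.
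This event is invariant, so we condition on it and retain stationarity.
Let $\pi$ be the invariant measure, and assign heights to vertices and
edges by
$$u(x)=\log\pi(x),\qquad u(xy)=\log\max\{\pi(x)p(x,y),\,\pi(y)p(y,x)\}.$$
Invariance of $\pi$ gives
\begin{equation}\label{slope}
0\le u(x)-u(xy)\le\log\frac1{p(x,y)} .
\end{equation}
Heights are defined only up to a common additive constant. Their
differences are stationary, and mass transport will be applied only to
quantities that depend on differences. The first two steps below use
neither (\ref{moment}) nor $(c)$.

\medskip
{\it Step 1: the vertex $o$ has many partners.} Attach to the vertices
independent labels $U(x),V(x)$, uniform on $[0,1]$ and independent of the
environment. Let $\ee=1/20$, let $n$ run through $2,4,8,\ldots$, and put
$Z_n=\{x:U(x)\le1/n\}$. Given the environment and the labels, let
$H_n(x,y)$ be the probability that the walk from $x$ visits $y$ strictly
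before $Z_n$, time zero included. It vanishes if $x$ or $y$ lies in $Z_n$.
Put $M_n(y)=\sum_xH_n(x,y)$. Each new vertex met by the walk lies in $Z_n$
with probability $1/n$, so by mass transport
\begin{equation}\label{mass}
\E M_n(o)=\E\sum_yH_n(o,y)=n-1 .
\end{equation}
Call $x$ and $y$ {\em $n$-partners} if $H_n(x,y)$ and $H_n(y,x)$ are both
at least $n^{-\ee}$. Let $B_n$ be the event that $o$ has at least
$n^{1-\ee}$ $n$-partners. We claim that almost surely $B_n$ occurs for
infinitely many $n$.

Let $g_n$ be the expected number of visits to $o$ before $Z_n$, for the
walk started at $o$. It is finite, and it increases to infinity by
recurrence. Stopping the walk on $Z_{n/2}$ shows that
$$g_n-g_{n/2}\le r_ng_n,\qquad\mbox{where}\quad
r_n=\sum_{z\in Z_{n/2}}H_n(o,z)H_n(z,o).$$
It follows that $\sum_nr_n=\infty$ almost surely. Given the environment
and $Z_n$, a vertex outside $Z_n$ lies in $Z_{n/2}$ with probability at
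most $2/n$. If $z$ is not an $n$-partner of $o$, then
$H_n(o,z)H_n(z,o)\le n^{-\ee}(H_n(o,z)+H_n(z,o))$. By (\ref{mass}),
$$\E\,[\,r_n;B_n^c\,]\le\frac2n\big(n^{1-\ee}+2n\cdot n^{-\ee}\big)=6n^{-\ee}.$$
So the sum of $r_n$ over those $n$ for which $B_n$ fails is almost surely
finite, and the claim follows.

\medskip
{\it Step 2: sealing the wells.} We construct heights $w_0\le u$, equal to
$u$ on vertices, such that $u-w_0$ is stationary and
\begin{equation}\label{cheap}
\E\big(u(oy)-w_0(oy)\big)^q<\infty\qquad\mbox{for all }y\sim o .
\end{equation}
They will have the property that almost surely, for infinitely many $n$,
there is a set $A\ni o$ with
\begin{equation}\label{well}
|A|\le n^2\qquad\mbox{and}\qquad
w_0\le u(o)-\tfrac9{20}\log n\ \mbox{ on }\partial A .
\end{equation}

Fix $n$ and $z\notin Z_n$. Let $f=H_n(\cdot,z)$, and let $\rho>0$ be the
probability that the walk from $z$ hits $Z_n$ before returning to $z$. The
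function $f$ equals $1$ at $z$, vanishes on $Z_n$ and is harmonic
elsewhere. Therefore
$$\sum_yp(x,y)\big(f(y)-f(x)\big)^2
=\sum_yp(x,y)f(y)^2-f(x)^2+2\rho\,{\bf 1}_{\{x=z\}} .$$
Sum this along an excursion from $z$ cut off at time $N$, and take
expectations over the walk. The first two terms on the right telescope to
a nonpositive total, because $f\le f(z)$. Letting $N\to\infty$ yields
$$\sum_{x,y}\pi(x)p(x,y)\big(f(y)-f(x)\big)^2\le2\pi(z)\rho .$$
With $\theta_{n,z}=\log(\pi(z)\rho)-\frac12\log n$, we obtain
\begin{equation}\label{energy}
\sum_{{\rm edges}\ xy}e^{u(xy)-\theta_{n,z}}\big(f(x)-f(y)\big)^2\le2\sqrt n .
\end{equation}

Define the cost of a finite set $A$ to be
$\sum_{xy\in\partial A}(u(xy)-\theta_{n,z})_+^q$. Consider the sets
$\{f>\tau\}$ with $n^{-\ee}/2<\tau<n^{-\ee}$. They are nested, and each
has at most $2n^\ee M_n(z)$ vertices. If $\tau$ is chosen uniformly, an
edge $xy$ lies in the boundary with probability at most
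$2n^\ee|f(x)-f(y)|$, and at most $2Dn^\ee M_n(z)$ edges can do so. Since
$a_+^q\le Ce^{a/2}$ for real $a$, the Cauchy--Schwarz inequality and
(\ref{energy}) bound the average cost by
\begin{equation}\label{cost}
Cn^{\ee}\cdot n^{1/4}\cdot\big(n^\ee M_n(z)\big)^{1/2}.
\end{equation}
Let $A_{n,z}$ be the smallest of these sets that has minimal cost.

Call $z$ an {\em $n$-center} if $z\notin Z_n$ and $V(z)\le n^{2\ee-1}$.
Define $w_0(xy)$ to be the infimum of $u(xy)$ and of all $\theta_{n,z}$
for which $z$ is an $n$-center and $xy\in\partial A_{n,z}$. Let each
$n$-center $z$ send the amount $(u(xy)-\theta_{n,z})_+^q$ to both ends of
each edge $xy\in\partial A_{n,z}$. Mass transport, (\ref{cost}) and
(\ref{mass}) give
$$\sum_{y\sim o}\E\big(u(oy)-w_0(oy)\big)^q
\le C\sum_nn^{2\ee-1}\,n^{3\ee/2+1/4}\,n^{1/2}=C\sum_nn^{-3/40}.$$
The sum is finite because $n$ runs through powers of two. This proves
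(\ref{cheap}).

Given $B_n$, the probability that no $n$-partner of $o$ is an $n$-center
is at most $\exp(-n^\ee)$. Also $\P(M_n(o)>n^{1+\ee})\le n^{-\ee}$. By
Step~1 and the Borel--Cantelli lemma, there are almost surely infinitely
many $n$ for which $M_n(o)\le n^{1+\ee}$ and some $n$-partner $z$ of $o$
is an $n$-center. For such $n$ and $z$ we check (\ref{well}) with
$A=A_{n,z}$.

This set contains $o$ because $H_n(o,z)\ge n^{-\ee}$. The inequality
$H_n(x,o)\ge H_n(x,z)H_n(z,o)$ gives $M_n(z)\le n^\ee M_n(o)$, so
$|A|\le2n^{1+3\ee}\le n^2$ for large $n$. The walk from $z$ begins on
average $1/\rho$ excursions before it hits $Z_n$, and each visits $o$ with
probability at most $\pi(o)/\pi(z)$. Hence
$$n^{-\ee}\le H_n(z,o)\le\frac{\pi(o)}{\pi(z)\rho},$$
which says that $\theta_{n,z}\le u(o)-(\frac12-\ee)\log n$. This proves
(\ref{well}).

\medskip
{\it Step 3: paying for the walls.} Walls of different scales may share
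edges. To avoid counting a slope twice, we remove the walls one scale at a
time. Put $s_j=2^j$ for $j\ge1$. Suppose that $w_{j-1}$ has been defined
and that no edge is higher than either of its endpoints, as is the case
for $w_0$. For real $\theta$, the vertices and edges with $w_{j-1}>\theta$
form a subgraph. Call the vertex set of a component of this subgraph a
cluster at level $\theta$. Any two clusters, whatever their levels, are
nested or disjoint. Let ${\cal K}_j$ consist of the maximal ones among the
clusters with at most $e^{40s_j}$ vertices. This is a stationary family of
disjoint finite sets.

For $K\in{\cal K}_j$ let $\theta_K$ be the maximum of $w_{j-1}$ on
$\partial K$. On the vertices of $K$ and the edges touching $K$, set
$$F_j=\min\{(w_{j-1}-\theta_K)_+,\,s_j\}.$$
This vanishes on $\partial K$, so different sets $K$ give no conflict. Set
$F_j=0$ elsewhere, and define
$$w_j=w_{j-1}-F_j,\qquad \Delta_j(x,y)=F_j(x)-F_j(xy).$$
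Then $0\le\Delta_j(x,y)\le w_{j-1}(x)-w_{j-1}(xy)$. So under $w_j$, too,
no edge is higher than its endpoints, and the induction continues. By
telescoping,
\begin{equation}\label{budget}
\Delta_j(x,y)\le s_j,\qquad
\sum_j\Delta_j(x,y)\le\sigma(x,y):=w_0(x)-w_0(xy).
\end{equation}

Say that $x$ is {\em enclosed at stage $j$} if $F_j(x)=s_j$. Then
\begin{equation}\label{often}
\mbox{almost surely, $o$ is enclosed at infinitely many stages.}
\end{equation}
To see this, take a large $n$ and a set $A$ as in (\ref{well}), and choose
$j$ with $10s_j\le\log n<20s_j$. We have $|A|\le e^{40s_j}$, and
$w_{j-1}\le w_0\le u(o)-4s_j$ on $\partial A$. On the other hand,
$w_{j-1}(o)\ge u(o)-s_1-\cdots-s_{j-1}\ge u(o)-s_j$. The cluster of $o$ at
level $\theta=w_{j-1}(o)-s_j$ therefore lies inside $A$, and so inside
some $K\in{\cal K}_j$. Either $K$ is this cluster or it is a cluster at a
lower level. In both cases $\theta_K\le\theta$, and $F_j(o)=s_j$.

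Now we use $(c)$. Fix $K\in{\cal K}_j$, let $N_K$ count its vertices
enclosed at stage $j$, and let $f$ be the function on vertices equal to
$F_j$ on $K$ and zero elsewhere. For $x\in K$ and $y\sim x$ we have
$F_j(xy)\le f(y)$, and hence
\begin{equation}\label{grad}
f(x)-f(y)\le\Delta_j(x,y).
\end{equation}
Note also that $\log(1+|K|)\le41s_j$. If $q\ge1$, then (\ref{profile})
applied to $f$ gives
$$N_K\le C\sum_{x\in K}\sum_{y\sim x}\Delta_j(x,y)^q .$$
If $q<1$, apply (\ref{iso}) to the sets $\{f>a\}$ and integrate over
$0<a<s_j$. This gives
$$N_K\le C\sum_{x\in K}\sum_{y\sim x}s_j^{q-1}\Delta_j(x,y) .$$
Write $T_j(x,y)$ for the summand in either case. Let each vertex of $K$
share its contribution to each side equally among the vertices of $K$.
Mass transport then shows that
\begin{equation}\label{prob}
\P(o\mbox{ is enclosed at stage }j)\le C\sum_{y\sim o}\E\,T_j(o,y).
\end{equation}
By (\ref{budget}), $\sum_jT_j\le\sigma^q$ when $q\ge1$, while for $q<1$
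$$\sum_jT_j\le\sum_js_j^{q-1}\min\{s_j,\sigma\}\le C\sigma^q .$$
Finally $\E\,\sigma(o,y)^q<\infty$ by (\ref{slope}), (\ref{moment}) and
(\ref{cheap}). The probabilities in (\ref{prob}) are thus summable, which
contradicts (\ref{often}). So $(a)$ holds.

\medskip
$(ii)$ Now $q=1$, but $\sigma$ may have infinite mean. We show that the
walls can be charged entirely to vertices at which the environment is well
behaved. Let $r$ be the range of dependence, and let $b$ be the size of a
ball of radius $r$. Call $x$ {\em good} if $p(x,y)\ge\delta$ for all
$y\sim x$, and let $\beta$ be the probability that $o$ is not good. Then
$\beta\to0$ as $\delta\to0$.

For a finite connected set $A$, let $\partial^*A$ consist of the edges
from $A$ to the infinite components of its complement. This is a minimal
cutset separating any vertex of $A$ from infinity. It is the boundary of a
finite set containing $A$, and $t/\log(1+t)$ is increasing, so (\ref{iso})
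gives $|\partial^*A|\ge c|A|/\log(1+|A|)$. Call a vertex $v$ {\em sound}
if, for every finite connected $A\ni v$, at least half of the edges of
$\partial^*A$ have a good endpoint in $A$.

Consider a cutset $\partial^*A$ of size $m$ that violates this
requirement. Among its at most $m$ inner endpoints there are at least
$m/(2Db)$ that are not good and lie at mutual distances greater than $r$.
Simple random walk on $G$ is transient by part~$(i)$, so the cutset bound
of Easo, Severo and Tassion applies, and
\begin{equation}\label{sound}
\P(o\mbox{ is not sound})\le\sum_{m\ge1}\big(2\Lambda\beta^{1/(2Db)}\big)^m
\ \longrightarrow\ 0\qquad\mbox{as }\delta\to0 .
\end{equation}
Treating components separately, we see that for any finite set $A$ the
number of edges leaving $A$ from good vertices is at least
\begin{equation}\label{goodiso}
\frac c2\cdot\frac{|\{v\in A:v\mbox{ is sound}\}|}{\log(1+|A|)} .
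\end{equation}

Suppose that recurrence has positive probability, and condition on it. By
(\ref{sound}) we may fix $\delta$ so that $o$ is sound with positive
conditional probability. Everything in the preceding argument up to and
including (\ref{grad}) remains valid, since it used only stationarity and
recurrence. Apply (\ref{goodiso}) to the sets $\{f>a\}$ and integrate over
$0<a<s_j$. The number of sound vertices of $K\in{\cal K}_j$ that are
enclosed at stage $j$ is then at most
$$C\sum_{x\in K,\ x\ {\rm good}}\ \sum_{y\sim x}\Delta_j(x,y).$$
Mass transport, (\ref{budget}), (\ref{slope}) and (\ref{cheap}) now give
\begin{align*}
\sum_j\P(o\mbox{ is sound and enclosed at stage }j)
&\le C\sum_{y\sim o}\E\,[\,\sigma(o,y);\,o\mbox{ is good}\,]\\
&\le C\sum_{y\sim o}\Big(\log\frac1\delta+\E\big(u(oy)-w_0(oy)\big)\Big)<\infty .
\end{align*}
But (\ref{often}) makes the left side infinite. This contradiction
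completes the proof. \hfill$\Box$

\bigskip
{\bf Remarks:}

\medskip
\noindent 1. The lamplighter group $(\Z/2\Z)\wr\Z^d$ has F\o lner function
of order $\exp(k^d)$ (Erschler 2003). On it, therefore, (\ref{moment})
forces transience precisely when $q\ge1/d$, while i.i.d.\ environments are
transient with arbitrary tails. In particular, stationarity alone would
not suffice in part~$(ii)$. The link between integrability and
isoperimetric profile in part~$(i)$ has an analogue for orbit equivalence,
found by Delabie, Koivisto, Le Ma\^{\i}tre and Tessera (2022). Retaining
isoperimetry under percolation by a union bound, as in (\ref{sound}), is a
standard device; see Pete (2008).

\medskip
\noindent 2. Grigorchuk and Pansu have conjectured that the F\o lner
function of a finitely generated group is either polynomial or at least
exponential (see Grigorchuk 2014). If so, part~$(ii)$ settles Kalikow's
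problem on every group that is not virtually nilpotent.

The hypothesis of~$(ii)$ is strictly weaker than exponential growth. It
holds for the first Grigorchuk group, by an argument of the kind used by
Erschler and Zheng (2020). This group acts on the binary tree, transitively
on each level. For each $m$ it has a nontrivial element of length at most
$2^{m+2}$ that acts only below one vertex of level $m$: iterate Lysionok's
substitution on the word $(ab)^2$ in the usual generators (see de la Harpe
2000, Chapter VIII). Conjugation gives $2^m$ nontrivial elements
$\gamma_i$ with disjoint supports and lengths at most $6\cdot2^m$. Suppose
$|\partial A|\le2^{-m}|A|/12$, and let $X$ be uniform on $A$. Then
$X\gamma_i\in A$ with probability at least $1/2$ for each $i$. The chain
rule for entropy, applied in the cosets of the direct product of the
groups $\langle\gamma_i\rangle$, gives $\log|A|\ge2^{m-1}\log2$. Taking
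$m$ maximal proves (\ref{iso}) with $q=1$.

\medskip
\noindent 3. Condition $(c)$ fails for every $q$ on groups of polynomial
growth, and Kalikow's problem on $\Z^d$ is not resolved here. Steps~1
and~2 hold on every group, however. A recurrent i.i.d.\ environment on
$\Z^d$ would have to produce the wells (\ref{well}) around the origin at
infinitely many scales. Part~$(i)$ shows that stationarity and logarithmic
moments cannot exclude such wells on a lattice, so independence would have
to be used in an essential way.

\renewcommand{\baselinestretch}{1.0}\normalsize
\end{document}
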